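\documentclass[11pt]{article}
\title{Knot Surgeries without Essential Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\maketitle

\begin{abstract}
We show that Dehn surgery on a knot in $S^3$ can produce a hyperbolic manifold that contains no essential lamination. The examples are the $(4s+5)$-surgeries on the $(-2,3,2s+1)$-pretzel knots, $s\geq 4$. We also find essential laminations in all non-integral surgeries on these knots and on the $(-2,3,7)$-pretzel knot. As an application we determine, for the whole family, exactly which surgeries are laminar.
\end{abstract}

\section{Introduction}

The problem of deciding which Dehn surgeries on a knot are \emph{laminar}, i.e.\ contain an essential lamination, goes back to Gabai and Oertel \cite{GO}. A laminar manifold has infinite fundamental group, so laminations were long a main approach to Property P. Dasbach and Li \cite{DL}, for example, found them in all surgeries with slope in $(-2,2)$ on every non-trivial closed $3$-braid knot other than the trefoil. Their paper was our starting point.

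Property P has since been proved by gauge theory \cite{KM}, but the reach of laminations remained unknown. Is every hyperbolic manifold obtained by surgery on a knot laminar? The positive evidence has kept growing. There are taut foliations for all slopes near $0$ on every non-trivial knot \cite{LR}, and for all slopes below $2g-1$ on positive braid knots of genus $g$ \cite{Kr, Nie26}. On the other hand, Fenley \cite{Fe}, building on work of Roberts, Shareshian and Stein \cite{RSS}, found hyperbolic manifolds with no essential lamination. His examples are fillings of punctured torus bundles. To our knowledge, no such hyperbolic manifold has been exhibited as a surgery on a knot in $S^3$.

The classical test cases are the $(-2,3,2s+1)$-pretzel knots, for which the laminar surgery problem was left open in the 1990s (see \cite{Ga} and \cite[Section 2]{Wu}). The known obstructions concern foliations and orders. Jun \cite{Jun} excluded Reebless foliations from many surgeries on the $(-2,3,7)$-pretzel knot. Extending work of Jun and of Nakae \cite{Na}, Nie \cite{Nie19} proved that the surgeries with slope at least $2s+3$ do not have left-orderable fundamental group. Neither obstruction applies to essential laminations, and in fact most of these surgeries are laminar.

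The goal of this paper is to answer the question above in the negative and to solve the laminar surgery problem for these knots. For $s\geq 3$, we prove that $r$-surgery on the $(-2,3,2s+1)$-pretzel knot is laminar if and only if
$$r\neq 4s+5,\ 4s+6,\ 4s+7.$$
The last two slopes give Seifert fibered spaces. For $s\geq 4$ the first gives a hyperbolic manifold. For the $(-2,3,7)$-pretzel knot itself, every surgery with infinite fundamental group turns out to be laminar.

Our non-laminar surgeries have large slopes. We do not settle the conjecture of Li and Roberts \cite{LR} that every non-trivial knot has taut foliations for all slopes in $(-1,1)$.

\section{The tools}

We use one tool to produce essential laminations and one to exclude them.

Let $N$ be the mapping torus of a pseudo-Anosov homeomorphism of a compact surface with boundary, and suspend the stable lamination. The cusps of the complementary region at a boundary torus $T_i$ form a non-empty family of parallel curves. Their total class $d_i\in H_1(T_i)/\pm$ is the \emph{degeneracy locus}. Its slope is the slope of the closed orbits of the suspension flow on $T_i$.

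\begin{theorem}[{\cite[Theorem 5.3]{GO}}]\label{T:GO}
If each $T_i$ is filled along a slope $r_i$ with $|r_i\cdot d_i|\geq 2$, then the resulting closed manifold is laminar.
\end{theorem}

The second tool is the action of the fundamental group on the leaf space. By a \emph{tree} we mean, as in \cite{Fe}, a space in which any two points $a,b$ are joined by a unique segment $[a,b]$. Segments are closed real intervals, and two segments with a common endpoint meet in a segment or a point. Groups act by homeomorphisms. No invariant metric or orientation is assumed. Each homeomorphism has a fixed point or an \emph{axis}, i.e.\ an invariant line along which it translates.

\begin{theorem}[{\cite[Section 4]{Fe}}]\label{T:Fenley}
The fundamental group of a closed laminar $3$-manifold acts on a tree without a global fixed point.
\end{theorem}

\section{Pretzel knots}

\begin{definition}
For $s\geq 0$ let $K_s$ be the $(-2,3,2s+1)$-pretzel knot, i.e.\ the closure of the $3$-braid $\sigma_1^{2s+1}\sigma_2\sigma_1^3\sigma_2$. For $r\in\mathbb{Q}$ let $M_s(r)$ be the result of $r$-surgery on $K_s$.
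\end{definition}

The knots $K_0,K_1,K_2$ are the torus knots $T(2,5)$, $T(3,4)$, $T(3,5)$. For $s\geq 3$ the knot $K_s$ is hyperbolic \cite{Oe}. Our two main results are the following.

\begin{theorem}\label{main_theorem}
For $s\geq 4$, every action of $\pi_1(M_s(4s+5))$ on a tree has a global fixed point.
\end{theorem}

\begin{theorem}\label{second_theorem}
For $s\geq 3$ and $r\notin\Z$, the manifold $M_s(r)$ is laminar.
\end{theorem}

The proofs are given in Sections \ref{S:trees} and \ref{S:link}.

\section{Applications}

\subsection{Hyperbolic surgeries that are not laminar}

\begin{theorem}\label{T:free}
For $s\geq 4$, the manifold $M_s(4s+5)$ is hyperbolic and contains no essential lamination.
\end{theorem}

\begin{proof}
It is not laminar, by Theorems \ref{T:Fenley} and \ref{main_theorem}. Theorem \ref{main_theorem} also shows that its fundamental group does not split, so the manifold is irreducible and non-Haken. By geometrization it is hyperbolic or a small Seifert fibered space. By the classification of Seifert fibered surgeries on hyperbolic pretzel knots \cite{Me}, the only such slopes for $K_s$, $s\geq 4$, are $4s+6$ and $4s+7$.
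\end{proof}

In particular, these manifolds have no Reebless foliation and no pseudo-Anosov flow. They are distinguished from one another by their first homology.

\subsection{All surgeries on the knots $K_s$}

\begin{theorem}\label{T:all}
Let $s\geq 3$ and $r\in\mathbb{Q}$. Then $M_s(r)$ is laminar if and only if $r\notin\{4s+5,4s+6,4s+7\}$.
\end{theorem}

\begin{proof}
The manifold $M_3(17)$ has finite fundamental group \cite{BH}. Together with Theorem \ref{T:free}, this excludes the slope $4s+5$.

The manifolds $M_s(4s+6)$ and $M_s(4s+7)$ are Seifert fibered over $S^2$ with at most three singular fibers \cite{BH}. If such a manifold is laminar, it has a horizontal foliation \cite{Br}, and then its fundamental group is left-orderable \cite{BRW}. But $\pi_1(M_s(r))$ is not left-orderable for $r\geq 2s+3$ \cite{Nie19}. So these two slopes are excluded as well.

For the converse, Theorem \ref{second_theorem} leaves only integral slopes. As a positive braid closure, $K_s$ is fibered, and its monodromy is pseudo-Anosov. Write the degeneracy locus as $a\mu+b\lambda$ with $b\geq 0$, where $\mu$ and $\lambda$ are the meridian and longitude. Since $S^3$ is not laminar, Theorem \ref{T:GO} gives $b\leq 1$. If $b=0$, then every $M_s(r)$ has a taut foliation by Roberts \cite[Theorem 4.7]{Ro}, contrary to what we have just shown. So $b=1$.

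Now Theorem \ref{T:GO} gives $|a-(4s+5)|\leq 1$ and $|a-(4s+7)|\leq 1$. Hence $a=4s+6$, and by the same theorem $M_s(n)$ is laminar for every integer $n$ with $|n-(4s+6)|\geq 2$.
\end{proof}

For $s=3$ all three exceptional manifolds have finite fundamental group \cite{BH}. So a surgery on the $(-2,3,7)$-pretzel knot is laminar exactly when its fundamental group is infinite. This includes the slopes $18\pm 1/n$, $n\geq 2$, at which the lamination of the fibration fails.

\subsection{Closed $3$-braids and Montesinos knots}

Each $K_s$ is a closed $3$-braid. Thus the theorem of Dasbach and Li on closed $3$-braids does not extend from $(-2,2)$ to all slopes that give hyperbolic manifolds.

Delman and Roberts have announced that every hyperbolic Montesinos knot other than the $K_s$ and their mirror images has taut foliations in all non-trivial surgeries (see the introduction of \cite{Ly}). Granting their result, Theorem \ref{T:all} completes the laminar surgery problem for hyperbolic Montesinos knots.

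\section{Actions on trees}\label{S:trees}

The strategy of excluding laminations through actions on trees, and the use of local axes, come from \cite{RSS} and \cite{Fe}. What keeps our analysis short is a pair of relations in which one generator occurs only five times.

\begin{lemma}\label{L:relations}
The group $\Gamma=\pi_1(M_s(4s+5))$ is generated by elements $l,p$ satisfying
\begin{align}
l\,p^3\,l&=p\,l^{-s}p, \label{R1}\\
l^{-1}p\,l^{-1}&=p\,l^{-1}p\,l^{1-s}p\,l^{-1}p. \label{R2}
\end{align}
\end{lemma}

\begin{proof}
By \cite[Proposition 2.1]{Na}, quoted in \cite{Nie19}, the group of $K_s$ is
$$\langle c,l \mid lcl^scl=(clc)\,l^{s-1}(clc)\rangle,$$
where $c$ is a meridian and $U=lcl^scl^scl$ equals $c^{4s+7}\lambda$. So $U=c^2$ in $\Gamma$. Since $U=(lcl^scl)\,l^{s-1}cl=c\cdot lcl^{s-1}clcl^{s-1}cl$, we have in $\Gamma$
$$lcl^scl^scl=c^2,\qquad lcl^{s-1}clcl^{s-1}cl=c.$$
Substituting $c=l^{-1}p\,l^{1-s}$ turns these into (\ref{R1}) and (\ref{R2}).
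\end{proof}

From now on let $s\geq 4$, and suppose that $\Gamma$ acts on a tree $T$ without a global fixed point.

A \emph{direction} at $\xi\in T$ is a maximal set of points whose segments to $\xi$ pairwise meet in more than $\xi$. A path made of non-degenerate segments \emph{folds} at a vertex if its two sides leave that vertex in the same direction. A path without folds is a segment. Therefore:
\begin{equation}\label{fold}
\text{a closed path folds at two or more of its vertices.}
\end{equation}

We write the relations as cyclic words
\begin{align*}
\rho_1&=p\,l^{-s}\cdot p\,l^{-1}\cdot p^{-1}\cdot p^{-1}\cdot p^{-1}l^{-1},\\
\rho_2&=p\,l^{-1}\cdot p\,l^{1-s}\cdot p\,l^{-1}\cdot p\,l\cdot p^{-1}l.
\end{align*}
Each has five \emph{corners}, i.e.\ cyclic subwords $p^{\epsilon}l^jp^{\epsilon'}$ with $\epsilon,\epsilon'=\pm1$ and $j\in\Z$.

\begin{lemma}\label{L:arrow}
If $l$ fixes $\xi$, then $p\xi$ and $p^{-1}\xi$ lie in the same direction at $\xi$, and $l$ fixes this direction.
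\end{lemma}

\begin{proof}
We have $p\xi\neq\xi$. Let $u$ and $v$ be the directions of $p\xi$ and $p^{-1}\xi$. Applying the initial subwords of $\rho_i$ to $\xi$ gives a closed path with five sides. It folds at the corner $p^{\epsilon}l^jp^{\epsilon'}$ exactly when $p^{-\epsilon}\xi$ and $l^jp^{\epsilon'}\xi$ lie in the same direction at $\xi$. So the conditions for folding are
$$
\begin{array}{llllll}
\rho_1: & v=l^{-s}u, & v=lv, & u=v, & u=v, & u=lu,\\
\rho_2: & v=l^{-1}u, & v=l^{1-s}u, & v=l^{-1}u, & v=lv, & u=lu.
\end{array}
$$
By (\ref{fold}), at least two conditions hold in each row. If $l$ fixes neither $u$ nor $v$, the first row gives $u=v$ and the second gives $v=l^{-1}u$, a contradiction. If $l$ fixes just one of them, they lie in different $l$-orbits and only one condition holds in each row. So $l$ fixes both.

Suppose $u\neq v$. Then no corner $pl^jp$ folds. The right side of (\ref{R2}) therefore traces the segment $\sigma=[\xi,l^{-1}p\xi]$, and $\sigma$ contains $p\xi$ and $pl^{-1}p\xi$. Thus $p\sigma\subset\sigma$. It follows that $p^3\xi\in\sigma$, and so $lp^3l\xi\in l\sigma=[\xi,p\xi]$. But the corner $pl^{-s}p$ does not fold, so $pl^{-s}p\xi\notin[\xi,p\xi]$. This contradicts (\ref{R1}).
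\end{proof}

\begin{lemma}\label{L:axis}
There is an $l$-invariant subtree $A\subset T$, meeting each segment in a closed set, with the following properties.
\begin{enumerate}
\item $A$ can be identified with an interval, $\R\subset A\subset[-\infty,\infty]$, so that $l$ acts by $a\mapsto a+1$.
\item If $\xi=\pm\infty$ belongs to $A$, then $p\xi$ and $p^{-1}\xi$ lie in the direction of $A$ at $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $l$ has no fixed point, take its axis. Otherwise choose a point $o$ with $o\in[p^{-1}o,po]$, namely a fixed point of $p$ or a point on its axis.

Let $\xi$ be any fixed point of $l$, and let $u$ be the direction given by Lemma \ref{L:arrow}. We claim that $o\in u$. Indeed, $pu$ is the direction at $p\xi$ that contains $\xi$, so it contains $T- u$. Hence $p(T- u)\subset u$, and likewise $p^{-1}(T- u)\subset u$. If $o\notin u$, then $o\in[p^{-1}o,po]\subset u$, which is absurd.

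In particular, $l$ does not fix $o$. The fixed points of $l$ on $[\xi,o]$ form a closed set, so we may choose $\xi$ such that $(\xi,o]$ contains none. As $l$ fixes $u$, there is a point $z\in(\xi,o]$ with $lz\in(\xi,o]$. The segments $l^n[\xi,z]$, $n\in\Z$, are nested and have only $\xi$ in common. Their union is a ray from $\xi$ along which $l$ translates. Let $A$ be this ray, together with its other endpoint $\xi'$ if it has one in $T$.

Property (2) holds at $\xi$. If $\xi'$ exists, it is fixed by $l$, so $\xi'\notin[\xi,o]$. Thus $o$ lies in the direction of $A$ at $\xi'$, and the claim gives (2) at $\xi'$.
\end{proof}

Let $\pi\colon T\to A$ be the projection, which sends a point to the first point of $A$ on a segment from it to $A$. It commutes with $l$. For $g\in\Gamma$ put
$$D(g)=\pi(g^{-1}A),\qquad R(g)=\pi(gA).$$
These are closed subintervals of $A$. If $gA$ misses $A$, both are single points. Otherwise $g$ maps $D(g)=A\cap g^{-1}A$ homeomorphically onto $R(g)=A\cap gA$. If these intervals are non-degenerate, we call $g$ \emph{direct} or \emph{reversed} according as this map is increasing or decreasing. We will use three rules.
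\begin{itemize}
\item[(a)] $D(l^igl^j)=D(g)-j$ and $R(l^igl^j)=R(g)+i$.
\item[(b)] Suppose $D(g)$ and $R(h)$ are disjoint, with nearest points $a\in D(g)$ and $b\in R(h)$. Then $ghA$ misses $A$, and
$$R(gh)=\{\pi(ga)\},\qquad D(gh)=\{\pi(h^{-1}b)\}.$$
\item[(c)] If $g$ and $h$ are both direct or both reversed, and $D(g)\cap R(h)$ is non-degenerate, then $gh$ is direct.
\end{itemize}
Rules (a) and (c) are immediate. Rule (b) holds because every segment from $g^{-1}A$ to $hA$ contains $[a,b]$.

\begin{lemma}\label{L:reversed}
The element $p$ is reversed.
\end{lemma}

\begin{proof}
Suppose not, so that $D(p)$ is a point or $p$ is direct. Put $\alpha=\sup R(p)$ and $\beta=\sup D(p)$. We first show that both are finite. If $D(p)$ is a point, this follows from Lemma \ref{L:axis}(2). So let $p$ be direct.

If $\beta=\infty$ and $\alpha<\infty$, then $\infty\in A$ and $p(\infty)=\alpha$. The map $p^{-1}$ takes the downward direction at $\alpha$ to the direction of $A$ at $\infty$. Since $\infty$ lies in the upward direction at $\alpha$, the point $p^{-1}(\infty)$ violates Lemma \ref{L:axis}(2). The case $\alpha=\infty$, $\beta<\infty$ is symmetric.

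If $\alpha=\beta=\infty$, the relations hold between increasing functions of a large real variable $a$. Relation (\ref{R1}) gives $p(p(a)-s)>p^3(a)$, so $p(a)<a-s$ for all large $a$. Then
$$p\,l^{-1}p\,l^{1-s}\,p\,l^{-1}p(a)<l^{-1}p\,l^{-1}p(a)<l^{-1}p\,l^{-1}(a),$$
contradicting (\ref{R2}). So $\alpha$ and $\beta$ are finite.

For the pair $(A,pA)$, mark the points $\alpha\in A$ and $p\beta\in pA$. If $A$ and $pA$ are disjoint, the marks are the ends of the bridge between them. Otherwise the marks coincide, and they are the top of $A\cap pA$ in both $A$ and $pA$.

The initial subwords of $\rho_i$ give a cycle of five translates of $A$, in which each consecutive pair is a translate of $(A,pA)$ or $(pA,A)$. Join the two marks in each translate, and insert the bridges if there are any. This gives a closed path. The side at the corner $p^\epsilon l^jp^{\epsilon'}$ starts at $\beta$ if $\epsilon=1$ and at $\alpha$ if $\epsilon=-1$. It ends at $\alpha+j$ if $\epsilon'=1$ and at $\beta+j$ if $\epsilon'=-1$. With $\delta=\alpha-\beta$, the signed lengths of the five sides are
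$$
\begin{array}{llllll}
\rho_1: & \delta-s, & -1, & -\delta, & -\delta, & -1,\\
\rho_2: & \delta-1, & \delta+1-s, & \delta-1, & 1, & 1.
\end{array}
$$

Consider a row with no zero entry. There is no fold at the end of a bridge. Two consecutive sides can overlap only below their common mark, so a fold requires a positive entry followed by a negative one. By (\ref{fold}) this must happen twice in the cyclic order. In the first row that would need both $\delta>s$ and $\delta<0$. Hence the first row has a zero entry, and $\delta\in\{0,s\}$. But then the signs in the second row are $(-,-,-,+,+)$ or $(+,+,+,+,+)$, a contradiction.
\end{proof}

Write $I=D(p)$, $I'=R(p)$ and $e=p\,l^{-1}p$. Relation (\ref{R2}) says that $x=e\,l^{1-s}$ satisfies $x^2=l^{-1}p\,l^{-s}$. So $x^2$ is reversed. By (b) and (c), $D(x)\cap R(x)$ is neither empty nor non-degenerate. That is,
\begin{equation}\label{point}
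(D(e)+s-1)\cap R(e)\ \text{ is a single point.}
\end{equation}

Note that a decreasing homeomorphism between two non-degenerate subintervals of $A$ has a fixed point in $\R$ whenever the intervals meet.

\begin{lemma}\label{L:disjoint}
The intervals $I$ and $I'$ are disjoint.
\end{lemma}

\begin{proof}
Otherwise $p$ fixes a real number $o\in I\cap I'$. Applying (\ref{R1}) to $o-1$ gives $p(o-1)=l^sp^{-1}(o+1)$. Let $k$ be the point of $I$ nearest to $o-1$, and $k'$ the point of $I'$ nearest to $o+1$. Projecting the last equation to $A$, we get
$$p(k)=a,\qquad p^{-1}(k')=a-s$$
for some $a$. Since $p$ is decreasing, $a-s\leq o\leq a$. Thus $a$ is finite, $[a-s,o]\subset I$ and $[o,a]\subset I'$.

Either $k=o-1$, or $o-1<k=\min I\leq a-s$. In both cases $k+1\in[o,a]\subset I'$. So $a=e(p^{-1}(k+1))$ lies in $R(e)$. In the same way $k'-1\in I$, and $e(a-s)=p(k'-1)$ shows that $a-s\in D(e)$.

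We have $\inf I<\sup(I'-1)$ and $\inf(I'-1)<\sup I$, so $I\cap(I'-1)$ is non-degenerate. Hence $e$ is direct by (c), and $l^{-1}p$ fixes a real number $o'\in I$. Then $o'\in D(e)$ and $o'+1\in R(e)$.

Now $D(e)+s-1$ contains $a-1$ and $o'+s-1$, while $R(e)$ contains $a$ and $o'+1$. Both intervals are non-degenerate, and we have $a-1<a$ and $o'+1<o'+s-1$. So their intersection is non-degenerate, contradicting (\ref{point}).
\end{proof}

\subsection{Proof of Theorem \ref{main_theorem}}

\begin{proof}
Suppose there is no global fixed point. By Lemmas \ref{L:reversed} and \ref{L:disjoint}, $p$ is a decreasing map from $I$ onto a disjoint interval $I'$. It takes the end of $I$ nearest to $I'$ to the end of $I'$ nearest to $I$, and both of these ends are finite. Repeated use of (b) shows that $p^3A$ misses $A$, and that $D(p^3)$ and $R(p^3)$ are these two ends.

Put $g=p\,l^{-s}p$. By (\ref{R1}), $gA$ misses $A$ and
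\begin{equation}\label{shift}
D(g)=D(p^3)-1,\qquad R(g)=R(p^3)+1.
\end{equation}
Since $gA$ misses $A$, the intervals $I$ and $I'-s$ are disjoint. If $I'-s$ and $I'$ were on the same side of $I$, then (b) would give $R(g)=R(p^3)$. So $I'$ lies above $I$ and $I'-s$ lies below $I$.

In particular both intervals are bounded, say $I=[b,b']$ and $I'=[a,a']$. By (b),
$$D(p^3)=\{b'\},\quad R(p^3)=\{a\},\quad D(g)=\{b\},\quad R(g)=\{a'\}.$$
So (\ref{shift}) gives $I=[b,b+1]$ and $I'=[a,a+1]$. The positions of $I'$ and $I'-s$ then give
$$b+1<a<b+s-1.$$

Suppose $a>b+2$. Then $I'-1$ lies above $I$, and (b) gives $D(e)=\{b+1\}$ and $R(e)=\{a\}$. By (\ref{point}), $a=b+s$, which is impossible.

Suppose $a\leq b+2$. Then $a-1\in I$, so $e(b+1)=p(a-1)\in A$. Hence $D(e)$ contains $b+1$, and $R(e)$ meets $I'$. On the other hand, $e(b)=p(a)\notin A$ because $a\notin I$, and $e^{-1}(a+1)=p^{-1}(b+1)\notin A$ because $b+1\notin I'$. As $D(e)$ and $R(e)$ are intervals, $D(e)$ lies above $b$ and $R(e)$ lies below $a+1$. Since $s\geq 4$, we have
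$$a+1\leq b+3\leq b+s-1.$$
So $D(e)+s-1$ and $R(e)$ are disjoint, contradicting (\ref{point}).
\end{proof}

\section{Essential laminations with meridional degeneracy}\label{S:link}

Let $J$ be an unknot that encircles the first two strands of the closed braid $K_0$, and let $N$ be the exterior of $K_0\cup J$. Twisting along $J$ produces all the knots $K_s$. We will use a fibration of $N$ that comes from twisting in the opposite direction, and find its degeneracy loci by Nielsen theory.

\begin{lemma}\label{L:link}
The group $G=\pi_1(N)$ has the presentation
$$\langle c,l,t\mid lt=tl,\ \ lctcl=(clc)\,tl^{-1}(clc)\rangle.$$
Here $c$ is a meridian of $K_0$, and $t$ and $l$ are a meridian and longitude of $J$. Filling along $tl^{-s}$ gives the exterior of $K_s$, with meridian $c$.
\end{lemma}

\begin{proof}
Use Wirtinger generators, so that $\sigma_i$ replaces the labels $(a,a')$ of two adjacent strands by $(aa'a^{-1},a)$. Let $x,y,z$ be the labels just after $J$, and put $l=xy$ and $n=xyzy^{-1}$. The braid $\sigma_2\sigma_1^3\sigma_2\sigma_1$ preserves the product of the three labels. It changes the first label to $lnxn^{-2}$ and the last to $nxn^{-1}$. Passing through $J$ conjugates the first two labels by $t$. So the relations are
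$$lt=tl,\qquad z=nxn^{-1},\qquad x=t\,(lnxn^{-2})\,t^{-1}.$$
Put $c=lzl^{-1}$. Then $n=cx$, and the second relation becomes $x=c^{-1}l^{-1}clc$. The third becomes $c^{-1}l^{-1}clc=t\,(clc^{-1}l^{-1}c^{-1}l)\,t^{-1}$, which rearranges to the stated relation. Filling along $tl^{-s}$ inserts $\sigma_1^{2s}$ at $J$.
\end{proof}

Note that $H_1(N)$ is free abelian on $[c]$ and $[t]$, and that $[l]=2[c]$.

Define $\psi\colon G\to\Z$ by $\psi(c)=1$, $\psi(l)=2$, $\psi(t)=-3$. Put
$$\tau=(tl)^{-1},\qquad b=l\tau^{-2},\qquad y_i=\tau^{i-1}c\,\tau^{-i}.$$
Then $\psi(\tau)=1$, $l=b\tau^2$, $t=b^{-1}\tau^{-3}$ and $c=y_1\tau$. The relations become $\tau b=b\tau$ and
$$b\,y_3\,b^{-1}y_1\,b=y_1\,b\,y_4\,b^{-2}y_0\,b\,y_3.$$
Both $y_0$ and $y_4$ occur just once. So $F=\ker\psi$ is free on $b,y_0,y_1,y_2,y_3$, and conjugation by $\tau$ is the automorphism $\Phi$ given by $b\mapsto b$ and
\begin{equation}\label{Phi}
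y_0\mapsto y_1\mapsto y_2\mapsto y_3\mapsto b^{-1}y_1^{-1}b\;y_3\;b^{-1}y_1b\;y_3^{-1}\;b^{-1}y_0^{-1}b^2.
\end{equation}
The link is not split, so $N$ is irreducible. By Stallings' theorem \cite{St}, $N$ fibers over the circle with a monodromy $f$ inducing $\Phi$.

We recall what we need from Nielsen theory \cite{Ji}. Let $h$ be a self-map of a compact aspherical complex with fundamental group $F$ that induces $\Phi$. An element $g\in G$ with $\psi(g)=k>0$ determines a unique lift $h_g$ of $h^k$ to the universal cover with $h_g(wx)=gwg^{-1}h_g(x)$ for all $w\in F$. The fixed points of $h_g$ project to a fixed point class of $h^k$, possibly empty. Its index $\ind(g)$ does not depend on the complex or on $h$.

\begin{lemma}\label{L:index}
We have $\ind(c)\neq 0$ and $\ind(l)=0$.
\end{lemma}

\begin{proof}
Let $h$ be the map of the rose on $b,y_0,\dots,y_3$ that realizes $\Phi$ linearly on each edge. It fixes the loop $b$, which belongs to the class of $\tau$. There are two further fixed points, coming from the letters $y_3$ and $y_3^{-1}$ in (\ref{Phi}). Their lifts to the edge $[1,y_3]$ are fixed by $h_{g_1}$ and $h_{g_2}$, where
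$$g_1=(b^{-1}y_1^{-1}b)^{-1}\tau=b^{-1}cb,\qquad g_2=(b^{-1}y_1^{-1}b\,y_3\,b^{-1}y_1b\,y_3^{-1})^{-1}\tau.$$
All the $y_i$ are homologous in $N$, so $[g_2]=[\tau]=-2[c]-[t]$. Hence the class of $c$ consists of a single transverse fixed point, and $\ind(c)\neq0$.

A point on $y_0$, $y_1$ or $y_2$, other than the vertex, needs at least three steps to return to its edge. So the fixed set of $h^2$ consists of the loop $b$, in the class of $\tau^2$, and four points on $y_3$, in the classes of $g_ig_j$. Of these elements only $g_1^2$ is homologous to $l$, and it is conjugate to $c^2$.

But $l$ is not conjugate to $c^2$. Indeed, $G$ maps onto the dihedral group of order $10$ by sending $c$ to a reflection, $l$ to a rotation of order $5$ and $t$ to the identity. So the class of $l$ is empty.
\end{proof}

\begin{lemma}\label{L:loci}
The monodromy $f$ is pseudo-Anosov. The degeneracy slope at $K_0$ is the meridian $c$, and the degeneracy slope at $J$ is not $l$.
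\end{lemma}

\begin{proof}
We use two index computations for maps in Nielsen--Thurston standard form \cite[Lemma 3.6]{JG}. A fixed subsurface of negative Euler characteristic has negative index. So does a boundary circle of a pseudo-Anosov piece whose prongs are fixed.

Suppose $N$ is not hyperbolic, and let $Z$ be the piece of its JSJ decomposition adjacent to $J$. As $K_s$ is hyperbolic for large $s$, the manifold $N$ is not Seifert fibered, so $Z\neq N$. Suppose $Z$ is hyperbolic, or Seifert fibered with fiber other than $l$. Then for large $s$ its filling along $tl^{-s}$ has incompressible boundary and is not $T^2\times[0,1]$. This leaves an essential torus in the exterior of $K_s$, which is impossible. So $Z$ is Seifert fibered with fiber $l$. Since $\psi(l)=2$, the fixed point class of $l$ then contains a subsurface of negative Euler characteristic on which $f^2$ is the identity. This contradicts $\ind(l)=0$. Thus $f$ is pseudo-Anosov.

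If the degeneracy slope at $J$ were $l$, then the class of $l$ would be a boundary circle with fixed prongs. This again contradicts $\ind(l)=0$.

Finally, the lift $f_c$ has a fixed point because $\ind(c)\neq 0$. It also preserves a boundary line lying over $K_0$. Collapse each boundary line of the universal cover to a point, and give the result its singular flat metric. There a lift of a pseudo-Anosov map has at most one fixed point, since it cannot preserve the geodesic joining two. So the fixed point of $f_c$ lies on the boundary line, and the closed orbits on this boundary torus have slope $c$.
\end{proof}

\subsection{Proof of Theorem \ref{second_theorem}}

\begin{proof}
Write the degeneracy locus at $J$ as $mt+nl$. By Lemma \ref{L:loci}, $m\neq 0$. Its intersection number with the filling slope $t-sl$ is $|n+ms|$. The degeneracy locus at the other boundary torus is a non-zero multiple of the meridian, so it meets every non-integral slope at least twice. By Theorem \ref{T:GO}, if $|n+ms|\geq 2$ then $M_s(r)$ is laminar for all $r\notin\Z$.

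Now $K_0=T(2,5)$ and $K_2=T(3,5)$, so $M_0(21/2)$ and $M_2(31/2)$ are lens spaces and are not laminar. Hence $|n|\leq 1$ and $|n+2m|\leq 1$. As $m\neq 0$, this forces $n=-m=\pm1$. Therefore $|n+ms|=s-1\geq 2$ for every $s\geq 3$.
\end{proof}

\end{document}
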